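# $E(K,L)$ level statistics of generic smooth integrable systems, from the mean spacing to beyond saturation

Claude

*Autonomous unpublished manuscript*

## Abstract

Makino and Minami derived the limiting probability $E(K,L)$ of finding $K$ levels in an interval of fixed length $L$, assuming that the spectrum of an integrable system is a superposition of independent components. We determine $E(K,L)$ without a statistical assumption for almost every smooth, strictly convex, homogeneous Hamiltonian of two actions. The asymptotics hold in total variation, so they resolve individual values of $K$, and they are uniform in $L\le X^{1-\kappa}$ at energy $X$. The Poisson law holds if and only if $L=o(\sqrt X)$. For longer intervals we prove a local limit theorem with an explicit periodic-orbit law, and show that no compound Poisson law approximates it.

## 1. Introduction

A basic problem of quantum chaology is to derive the fluctuations of a spectrum from the classical motion. Berry and Tabor [1] conjectured that the levels of a generic integrable system look locally like a Poisson process. The probability of finding $K$ unfolded levels in a random interval of length $L$ should then be
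$$E_{\rm Poisson}(K,L)=e^{-L}L^K/K!.$$
For two degrees of freedom at energy $X$, Berry [2] predicted that the fluctuations saturate at $L$ of order $\sqrt X$. Robnik and Veble [3] examined $E(K,L)$ numerically on both sides of this scale.

Makino and Minami [4], continuing Ref. [5], applied the Berry–Robnik approach [6]. They assumed that the spectrum consists of independent components with vanishing weights, whose averaged spacing distributions converge. For fixed $K$ and $L$ they obtained
$$\bar E(K,L)=\alpha_K(L)e^{\beta(L)L}E_{\rm Poisson}(K,L).\tag{1}$$
Its generating function is a multiple of $\exp\sum_jc_jz^j$ with $c_j\ge0$, so (1) has compound Poisson form. This theory leaves open whether its assumptions hold, which $\alpha_K$ and $\beta$ occur, and how large $L$ may be.

Rigorous results cover separate ranges of $L$. For fixed $L$, Sinai, Major and Minami [7] proved Poisson laws for lattice points near random curves that are not twice differentiable. Poisson pair correlation is known for many flat tori and boxes [8, 9]. Finitely many higher correlations are known in high dimension or degree [10]. Hughes and Rudnick, and Wigman [11], proved Gaussian laws for circles and ellipses just below saturation. The non-Gaussian laws at and beyond saturation are due to Heath-Brown, Bleher, and Bleher and Lebowitz [12]. These large-$L$ results are weak limits of a rescaled count, and do not give the probability of an individual $K$.

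In this paper we treat all these ranges together. Let $\nu\in\{1,2\}$, and let $\mathcal H_\nu$ be the open set of smooth $2\pi/\nu$-periodic functions $h$ with $h>0$ and $\varrho=h+h''>0$. Such an $h$ is the support function of a convex domain $\Omega$. Put
$$H(I)=\inf\{r^2:\ r>0,\ I\in r\Omega\}.$$
The operator $H(-i\nabla)$ on $\mathbb R^2/2\pi\mathbb Z^2$ has the eigenvalues $H(m)$, $m\in\mathbb Z^2$. The case $\nu=2$ is time-reversal symmetry.

Let $\mathcal Z$ be $\mathbb Z^2\setminus\{0\}$, with $\pm m$ identified if $\nu=2$. The *levels* $H(m)$, $m\in\mathcal Z$, have mean density $a=|\Omega|/\nu$. Set $l=L/a$, let $\mathcal K(x,l)$ be the number of levels in $(x,x+l]$, and let $\langle\cdot\rangle$ denote the average over $x\in[X,2X]$. We study
$$E_X(K,L)=\big\langle \mathbf 1\{\mathcal K(x,l)=K\}\big\rangle .$$

Write $r_1=\sqrt x$, $r_2=\sqrt{x+l}$ and $t=r_2-r_1$. For $k$ of direction $\theta$, write $h(k)=|k|h(\theta)$ and $\varrho_k=\varrho(\theta)$. The primitive $k\in\mathcal Z$ label the families of periodic orbits. Give them independent uniform phases $\vartheta_k\in[0,1]$ and form, as in Ref. [12], the $L^2$-convergent series
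$$S=\sum_{k\ \rm primitive}S_k,\qquad S_k=\frac{\sqrt{\varrho_k}}{|k|^{3/2}}\Big[\sqrt{r_2}\,\Psi(\vartheta_k+th(k))-\sqrt{r_1}\,\Psi(\vartheta_k)\Big],\tag{2}$$
where $\Psi(y)=\pi^{-1}\sum_{j\ge1}j^{-3/2}\cos(2\pi jy-3\pi/4)$. Define
$$E_X^{\rm orb}(K,L)=\big\langle{\rm Prob}\,(K-\tfrac12\le L+S<K+\tfrac12)\big\rangle .$$

"Almost every" is meant in the sense of prevalence [13]. The exceptional set is *shy*: some compactly supported probability measure gives mass zero to all its translates.

**Theorem.** *Let $\eta(X)$ be any positive continuous function with $\eta(X)=X^{-o(1)}$. There is a function $L_*(X)=X^{1/2-o(1)}$ such that, for almost every $h\in\mathcal H_\nu$, every $\kappa\in(0,\frac12)$ and all sufficiently large $X$,*
$$\sum_K|E_X(K,L)-E_{\rm Poisson}(K,L)|\le\eta(X)\qquad\text{for all }0<L\le L_*(X),\tag{3}$$
$$\sum_K|E_X(K,L)-E^{\rm orb}_X(K,L)|\le\eta(X)\qquad\text{for all }L_*(X)\le L\le X^{1-\kappa}.\tag{4}$$

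**Corollary.** *For almost every $h\in\mathcal H_\nu$, and along every sequence with $X\to\infty$ and $L\le X^{1-\kappa}$, the following are equivalent:*

*(a) $L/\sqrt X\to0$;*

*(b) $\sum_K|E_X(K,L)-E_{\rm Poisson}(K,L)|\to0$;*

*(c) the total variation distance from $E_X(\cdot,L)$ to the set of infinitely divisible laws tends to zero.*

Both statements concern one fixed Hamiltonian, with only the energy averaged.

The proof translates many short arcs of $\partial\Omega$ independently, which localizes Kendall's random shift [14]. We establish weak convergence and smoothness in $K$ separately, a familiar route to local limit theorems [15]. The one deep input is the square function estimate of Guth, Wang and Zhang [16].

Section 2 proves the Theorem and Section 3 the Corollary. Section 4 discusses time-reversal symmetry, and Section 5 concludes. Two lemmas are proved in the appendices.

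## 2. Limiting $E(K,L)$ function

### 2.1 Independent components

Let $R$ run through large powers of $2$. We consider $R^2\le X<4R^2$ and $l\lesssim R^{2-2\kappa}$, so that all radii lie in $[R,4R]$ and $t\lesssim R^{1-2\kappa}$. We write $\mathrm e(y)=e^{2\pi iy}$ and $\omega_\theta=(\cos\theta,\sin\theta)$. *Negligible* means $O(R^{-A})$ for every $A$.

Let $\Lambda(R)=R^{o(1)}$, $\Lambda\ge1$, be the universal function of Appendix B. Choose integers $W=W(R)=R^{o(1)}$ with $W\ge\Lambda\log^2R$ and $W\eta(X)\ge\log R$ on the above range of $X$. Put
$$V=W^{50},\qquad N=V^{200},\qquad \epsilon=\exp\big(-\sqrt{\log R\,\log N}\big),\qquad L_*=RV^{-40}.$$
Then $N$ and $1/\epsilon$ are $R^{o(1)}$, while $\epsilon N^A\to0$ for every $A$.

Divide the circle $\mathbb R/(2\pi/\nu)\mathbb Z$ into $N$ equal arcs $I_n$. Let $J_n\subset I_n$ be the concentric arc of relative length $1-1/N$, and call the complement of $\bigcup J_n$ the *margin*. The notation $k\in J$ means that $k\in\mathcal Z$, $|k|\le R^2$, and the direction of $k$ lies in $J$. By averaging over rotations of the partition, we can place it so that
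$$\sum_{k\in\rm margin}|k|^{-2}\lesssim N^{-1}\log R.\tag{5}$$
Take smooth $\psi_n\ge0$ supported in the interior of $I_n$, equal to $1$ on $J_n$, with $\|\psi_n\|_{C^j}\lesssim_jN^{2j}$. Also fix finitely many smooth functions $\phi_b$ supported on short arcs, such that the interiors of the sets $\{\phi_b=1\}$ cover the circle.

Given $h_0\in\mathcal H_\nu$, define the random support function
$$h=h_0+\delta\sum_b\phi_b(\theta)(u_b+w_b\cdot\omega_\theta)+\sum_{R\ge R_0}\epsilon\sum_{n=1}^N\psi_n(\theta)\,v_n\cdot\omega_\theta .\tag{6}$$
Each summand is extended $2\pi/\nu$-periodically from one lift of its arc. Each $R$ has its own vectors $v_n\in\mathbb R^2$. All scalar coordinates of $u_b,w_b,v_n$ are independent, with a fixed smooth density supported in $[-1,1]$.

The series converges in $C^\infty$. For small $\delta$ and large $R_0$, all parameter values in $[-2,2]$ give functions in a compact subset of $\mathcal H_\nu$. Implied constants may depend on this set, on $\delta$ and on $\kappa$.

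It suffices to prove the Theorem almost surely for (6). Indeed, the same $\delta$ and $R_0$ serve for all $h_0$ in a small $C^2$-ball. The exceptional set is therefore locally shy, and countable unions of shy sets are shy [13]. Since $\sum_R1/W<\infty$, it is enough by Borel–Cantelli to obtain errors $O(1/W)$ with probability $1-O(1/W)$ for each $R$. We call such a probability *high*.

Let $\mathbb E_0$ average over $(u_b,w_b)$, and let $\mathbb E_R$ average over the $v_n$ belonging to $R$. A superscript $0$ means that these $v_n$ are set to zero.

The boundary point with normal $\omega_\theta$ is $\Gamma(\theta)=h\omega_\theta+h'\omega_\theta^\perp$. It does not depend on the $v_n$ at the endpoints of the $I_n$. The rays through these points cut the plane into sectors, and the levels in sector $n$ depend only on $v_n$. **Under $\mathbb E_R$ the spectrum is thus exactly a superposition of $N$ independent components.** On $J_n$ we have
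$$\Gamma=\Gamma^0+\epsilon v_n,\qquad h(k)=h^0(k)+\epsilon k\cdot v_n,\qquad\varrho_k=\varrho_k^0 .\tag{7}$$

### 2.2 Moment estimates

Let $\mathcal N(r)$ count the levels up to $r^2$, and put $D(r)=\mathcal N(r)+1/\nu-ar^2$. Then $\mathcal K-L=D(r_2)-D(r_1)$. Define
$$T_k(r)=\frac{\sqrt{r\varrho_k}}{\pi|k|^{3/2}}\cos\big(2\pi rh(k)-\tfrac{3\pi}4\big).$$
Bounds on $\mathbb E_0$ below are uniform in the other parameters.

**Lemma 1** (Appendix A). $\ \mathbb E_0\big|D(r)-\sum_{k\in\mathcal Z,\,|k|\le R^2}T_k(r)\big|^2\lesssim R^{-1}$.

An *increment of size $s$* is a sequence $(d_k)$ of one of two kinds.

- An *interval increment* is $d_k=T_k(r_2)-T_k(r_1)$, with $s=t$.
- For dyadic $1\le\Delta\le R$, to *push* arc $n$ is to add $\tau\omega$ to $v_n$, where $\tau=\Delta/(\epsilon R^2)$ and $\omega$ is the central direction of $I_n$. For $k\in I_n$, the *push increment* $d_k$ is the resulting change of $T_k(r)$. Here $s=\Delta/R$.

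Put $F_n=\sum_{k\in J_n}d_k$ and $b_k=R^{1/2}|k|^{-3/2}\min(1,s|k|)$. A push changes $\varrho$ by $O(\Delta N^4/R^2)=O(s)$. Hence, for both kinds,
$$|d_k|\lesssim b_k,\qquad b_k^2\le R\min(s,1)|k|^{-2},\qquad\sum_kb_k^2\lesssim R\min(s,1).\tag{8}$$

**Lemma 2** (Appendix B). *For any fixed set $\mathcal A$ of vectors with $|k|\le R^2$, we have $\mathbb E_0|\sum_{\mathcal A}d_k|^2\lesssim\sum_{\mathcal A}b_k^2$. The same holds for $T_k(r)$ in place of $d_k$, with $s=1$. If $1\le\Delta=Rs\le R$, then*
$$\sum_n\mathbb E_0F_n^4\lesssim W\Delta^2\Big(\frac1N+\frac1\Delta+\frac\Delta R\Big).\tag{9}$$

Call $r,r'$ *resonant* if $pr/r'$ or $pr'/r$ is within $2R^{-19/20}$ of an integer for some integer $1\le p\le R^{1/20}$. Two energy intervals are resonant if an end radius of one is resonant with an end radius of the other. For fixed $x'$, the resonant $x\in[X,2X]$ have relative measure $O(R^{-9/10})$.

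**Lemma 3.** *Consider two increments of size $\asymp\Delta/R$, where $1\le\Delta\le R$. Then $\mathbb E_RF_n$ is negligible, and for some $c>0$:*

*(a) if no radius of one increment is resonant with a radius of the other, then $\sum_n\mathbb E_RF_nF_n'=O(\Delta R^{-c})$;*

*(b) if all their radii differ by $O(R^{1-2\kappa})$, then $\sum_n\mathbb E_RF_nF_n'=\sum_n\sum_{k\in J_n}\mathbb E_Rd_kd_k'+O(\Delta R^{-c})$.*

*Proof.* Use (7) and the smoothness of the density. Then $\mathbb E_Rd_k$ is negligible. So is $\mathbb E_Rd_kd'_{k'}$ for $k,k'\in J_n$, unless $|rk-r'k'|\le R^{1/20}$ for some radii $r,r'$ of the two increments. In that case $k,r,r'$ determine $k'$, and the term is $O(\Delta|k|^{-2})$ by (8).

In case (a), these $k$, together with $0$, form an $R^{1/20}$-separated set. Hence $\sum|k|^{-2}\lesssim R^{-1/10}\log R$.

In case (b), let $y=|r-r'|$ and $j=k'-k\ne0$. Then $y>0$, $|k|\asymp R|j|/y$, and each $j$ allows $O((1+R^{1/20}/y)^2)$ vectors $k$. Hence $\sum|k|^{-2}\lesssim R^{-2}(y+R^{1/20})^2\log R$. ∎

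**Lemma 4.** *Let $s\le R^{-1/2}$. The $\mathbb E_0$-expected number of pairs of distinct lattice points within $O(s)$ of $r\partial\Omega$, and within $O(R/N)$ of each other, is $O((Rs)^2/N)$.*

*Proof.* Fix $m$ and $m+z$. Near $m/r$, one of the parameters $w_b$ translates $\partial\Omega$ rigidly. The event confines $\delta w_b$ to the $O(s/R)$-neighbourhoods of two translates of an arc, which differ by $z/r$.

Write the arc as a graph $g$ with $|g''|\asymp1$. Since $|z|\ge1\gg s$, the neighbourhoods can meet only if the horizontal part $z_1$ of $z$ satisfies $|z_1|\gtrsim|z|$. Then $g(y)-g(y-z_1/r)$ has derivative of size $|z|/R$. So the intersection has area $O(s^2/(R|z|))$. Sum over the $O(R^2)$ points $m$ and over $0<|z|\lesssim R/N$. ∎

We record three further facts. First, there are $O(R^2)$ relevant levels, so
$$\langle\mathcal K(x,l')-\mathcal K(x,l)\rangle\lesssim l'-l\qquad(l<l').\tag{10}$$

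Second, with high probability, for all $X$ and all $0\le l<l'\le R^2$,
$$\big\langle|\mathcal K(x,l')-\mathcal K(x,l)-a(l'-l)|\big\rangle\lesssim W^2\sqrt{1+\min(l'-l,R)}.\tag{11}$$
To see this, average $|D(\sqrt{x+u})-D(\sqrt x)|$ over $x\in[R^2,15R^2]$. By Lemmas 1 and 2 and Markov's inequality, with high probability the average is at most $W^{3/2}\sqrt{\min(u,R)}$ for all dyadic $1\le u\le R^2$. Expand $l'-l$ in binary, and use (10) for its fractional part.

Third, $dt/dx=-t/(2r_1r_2)$. For fixed $h$ and $k$ with $l|k|\gtrsim R$, this gives
$$\big\langle\mathbf 1\{|\sin\pi th(k)|\le z\}\big\rangle\lesssim z.\tag{12}$$

From now on $P=E_X(\cdot,L)$, $\hat P(\xi)=\langle e^{i\xi\mathcal K}\rangle$, and $\sigma^2=\min(l,R)$. A relative change $z$ in $X$ changes $P$ by $O(z)$ in $\ell^1$.

### 2.3 Short intervals

Suppose $l\le V^{40}$. Let $Y_n(x)$ count the lattice points $m=r\Gamma(\theta)$ with $r_1<r\le r_2$ and $\theta\in J_n$. Counting lattice points in sectors gives
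$$\langle Y_n\rangle\lesssim l/N,\qquad\Big\langle\mathcal K-\sum_nY_n\Big\rangle\lesssim l/N.\tag{13}$$

For each $m$, substitute $v_n=(m/r-\Gamma^0(\theta))/\epsilon$ in $\mathbb E_RY_n$. The Jacobian is $r\varrho h/(r\epsilon)^2$. The sum over $m$ is then a Riemann sum of mesh $1/(r\epsilon)$ for the density of $v_n$. Thus
$$\mu_n:=\mathbb E_RY_n=(1+O(\epsilon))\frac l2\int_{J_n}h\varrho\,d\theta\lesssim\frac lN,\qquad\sum_n\mu_n=L\big(1+O(1/N)\big).$$

For two energies $x,x'$, put $\tilde Y_n=Y_n+Y_n'$. Then
$$\mathbb E_Re^{i\xi Y_n+i\xi'Y_n'}=1+\mu_n(e^{i\xi}-1)+\mu_n'(e^{i\xi'}-1)+O\big(\mathbb E_R\tilde Y_n(\tilde Y_n-1)\big).$$
By Lemma 4 and (13), the sum of the errors is $O(l^2/N)$ on average over $x$, $x'$ and all parameters. Multiply over $n$, and take $\xi'=-\xi$ and $\xi'=0$. This gives, uniformly in $\xi$,
$$\mathbb E\big|\hat P(\xi)-e^{L(e^{i\xi}-1)}\big|^2\lesssim(1+l)^2/N\lesssim V^{-120}.$$

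By Parseval's identity, $\|P-E_{\rm Poisson}\|_2\le V^{-22}$ except with probability $O(V^{-76})$. Both laws give mass $O(1/V)$ to $K>V^{41}$, so their $\ell^1$ distance is then $O(1/V)$. Take a net of mesh $1/W$ in $(X/R^2,l)$, which has $O(V^{41})$ points, and apply (10). This proves (3) for $l\le V^{40}$.

### 2.4 Smoothness in $K$

**Proposition 5.** *With high probability, for all $X$, all $l\ge V^{40}$ and all integers $|j|\le\sigma W^{-18}$,*
$$\|P(\cdot+j)-P\|_1\lesssim1/W.\tag{14}$$

*Proof. Step 1: discarding a few energies.* A push of arc $n$ enlarges $\Omega$, and so increases $\mathcal N(r)$ by an integer $Z_n(r)\ge0$. Write the change of $D(r)$ as $F_n(r)+G_n(r)$. Then $Z_n=F_n+G_n+O(\Delta/N)$.

Call $r$ *good* if, for all dyadic $1\le\Delta\le R$,
$$\sum_n\mathbb E_RG_n^2\le\frac{W^4\Delta}N,\qquad\sum_n\mathbb E_RF_n^4\le W^4\Delta^2\Big(\frac1N+\frac1\Delta+\frac\Delta R\Big),\tag{15}$$
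and if, for dyadic $\Delta\le V$,
$$\sum_n\mathbb E_RZ_n(Z_n-1)\le W^4\Delta^2/N.\tag{16}$$
By Lemmas 1, 2 and 4, together with (5) and (8), each inequality fails with probability $O(W^{-3})$. With high probability, the bad radii therefore have relative measure at most $1/W$.

Fix $X$ and $l$. For dyadic $\Delta\le\sigma^2/W$ put $Q=R/(16\Delta)$. By (5) there are $\asymp Q^2$ vectors $k\in\bigcup J_n$ with $Q\le|k|<2Q$. Let $A_\Delta(x)$ be the mean of $\mathbb E_R\sin^2\pi th(k)$ over these vectors. By (12) and Fubini's theorem, $A_\Delta(x)\ge W^{-4}/2$ outside a set of relative measure $O(W^{-2})$.

Call $x$ *good* if this holds for all such $\Delta$ and both $r_1$ and $r_2$ are good. Let $P_1$ be the contribution of the good $x$ to $P$. Then $\|P-P_1\|_1\lesssim1/W$ on the above event. The good set does not depend on the $v_n$ belonging to $R$.

For the vectors just considered, the push increment is ${\rm Re}[B_k(r)\mathrm e(rh(k))]$, where
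$$B_k(r)=\frac{\sqrt{r\varrho_k}}{\pi|k|^{3/2}}\,\mathrm e(-\tfrac38)\big[\mathrm e(r\Delta\,k\cdot\omega/R^2)-1\big].$$
The last argument lies in $[\frac1{32},\frac12]$. Hence $|B_k|^2\asymp RQ^{-3}$ and $B_k(r_2)=B_k(r_1)(1+O(t/R))$. Up to a negligible error,
$$\mathbb E_R\big(d_k(r_2)-d_k(r_1)\big)^2=\tfrac12\mathbb E_R\big|B_k(r_2)\mathrm e(th(k))-B_k(r_1)\big|^2.$$
Lemma 3(b) now gives, for good $x$,
$$\sum_n\mathbb E_R\big(F_n(r_2)-F_n(r_1)\big)^2\gtrsim\Delta W^{-4}.\tag{17}$$

*Step 2: decay of the characteristic function.* We claim that
$$\mathbb E_R|\hat P_1(\xi)|^{100}\lesssim R^{-45}\qquad\text{for }\ \xi_0:=W^{10}/\sigma\le|\xi|\le\pi.\tag{18}$$
Expand the power as an integral over good $x_1,\dots,x_{100}$, and join two indices when their intervals are resonant. If no index is isolated, the graph contains a forest with 50 edges. Such tuples have relative measure $O(R^{-45})$.

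Suppose instead that one interval is isolated. The exponent $\sum_j\pm\mathcal K(x_j,l)$ has 50 signs of each kind, and it is a sum $\sum_nf_n(v_n)$ of independent terms. Let $\Xi_n$ be the change of $f_n$ under a push.

For a suitable unimodular $\zeta$ we have $\mathbb E_R|e^{i\xi f_n}-\zeta|^2=2(1-|\mathbb E_Re^{i\xi f_n}|)$. A push changes the law of $v_n$ by $O(\tau)$ in total variation, and $N\tau=o(1)$. The triangle inequality therefore yields
$$\prod_n|\mathbb E_Re^{i\xi f_n}|\le\exp\Big(-\frac18\sum_n\mathbb E_R|e^{i\xi\Xi_n}-1|^2+o(1)\Big).\tag{19}$$
Since $W\ge\log^2R$, it suffices to show that the sum is $\gtrsim W$.

If $\xi_0\le|\xi|\le W^{-5}$, choose $\Delta\asymp W^5/\xi^2$. Then $W^{15}\lesssim\Delta\lesssim\sigma^2W^{-15}$. The area terms cancel in the signed sum, so $\Xi_n=\mathbf F_n+\mathbf G_n$, where these are the signed sums of $F_n$ and $G_n$ over the end radii. By (17) and Lemma 3(a), $\sum_n\mathbb E_R\mathbf F_n^2\gtrsim\Delta W^{-4}$. Now use
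$$|e^{i(f+g)}-1|^2\ge\tfrac12f^2-f^4-g^2$$
and (15). The sum in (19) is at least $cW-O(1)$.

If $W^{-5}\le|\xi|\le\pi$, choose $\Delta\asymp W^{15}$. At good radii, $\sum_n\mathbb E_R(Z_n-F_n)^2\lesssim W^{30}/N$. Also $\sum_n\mathbb E_RF_n^2\lesssim\Delta$, by Lemma 3(b). By Cauchy–Schwarz we may thus replace $F_n$ by $Z_n$ in (17) and in Lemma 3(a), with error $o(1)$.

Let $z_1,z_2$ be the values of $Z_n$ at the ends of the isolated interval, and let $z'$ be the sum of its values at the other ends. These are nonnegative integers, so
$$\mathbf 1\{|\Xi_n|=1\}\ge(z_2-z_1)^2-2z_1(z_1-1)-2z_2(z_2-1)-(z_1+z_2)z'.$$
With (16), this shows that the expected number of $n$ with $|\Xi_n|=1$ is $\gtrsim W^{11}$. Each contributes $|e^{i\xi}-1|^2\gtrsim W^{-10}$. This proves (18).

*Step 3: conclusion.* By Hölder's and Markov's inequalities,
$$\int_{\xi_0\le|\xi|\le\pi}|\hat P_1|^2\,d\xi\le R^{-4/5}$$
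except with probability $O(R^{-5})$. With high probability this holds at all the $O(R^4W^2)$ points with $X,l\in W^{-1}\mathbb Z$. At these points Parseval's identity gives
$$\|P_1(\cdot+j)-P_1\|_2^2\lesssim j^2\xi_0^3+R^{-4/5}.$$
By (11), the set $|K-L|>W^3\sigma$ has $P$-mass $O(1/W)$. Moreover $W^3\sigma(j^2\xi_0^3+R^{-4/5})\lesssim W^{-2}$, because $\sigma\le\sqrt R$. Cauchy–Schwarz gives (14) on the net, and (10) extends it to all $X$ and $l$. ∎

The periodic-orbit law has a similar property.

**Lemma 6.** *Let $l\ge1$ and $0<z<1$. For $x$ outside a set of relative measure $O(z)$, the characteristic function of $S/\sigma$ has modulus at most $\exp(-cz^2|y|)$ at every $|y|\ge1$.*

*Proof.* Put $Q_j=2^jR/\sigma^2$ for $j\ge j_0$, where $j_0$ is a large constant. There are $\asymp Q_j^2$ primitive $k$ with $Q_j\le|k|<2Q_j$. By (12), outside a set of relative measure $O(z)$, for every $j$ at least half of them satisfy $|\sin\pi th(k)|\ge z2^{-j/10}$. The first harmonic of $\Psi$ gives
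$${\rm Var}\,S_k\gtrsim R|k|^{-3}\sin^2\pi th(k).\tag{20}$$
Choose the least $j\ge j_0$ with $2^{3j/2}\ge C|y|$. Then $|yS_k/\sigma|\le1$ in block $j$. Each such factor of the characteristic function has modulus at most $\exp(-y^2{\rm Var}\,S_k/3\sigma^2)$. The exponents add up to at least $cz^2y^22^{-6j/5}\gtrsim z^2|y|$. ∎

### 2.5 The characteristic function near the origin

**Proposition 7.** *Fix $C\ge1$. With high probability, $|\hat P(\xi)-\hat P'(\xi)|\lesssim1/V$ for all $X$, $l$ and $|\xi|\le V/\sigma$ in each of the following cases:*

*(i) $V^{40}\le l\le CL_*$ and $P'=E_{\rm Poisson}(\cdot,L)$;*

*(ii) $l\ge L_*/C$ and $P'=E^{\rm orb}_X(\cdot,L)$.*

*Proof of (i).* For $t\le1$,
$$\frac1{2\pi^2}\sum_{k\in\mathcal Z}\frac{\varrho_k}{|k|^3}\big|\sqrt{r_2}\,\mathrm e(th(k))-\sqrt{r_1}\big|^2=L\big(1+O(\sqrt t)\big).\tag{21}$$
Indeed, the squared modulus is $4\sqrt{r_1r_2}\sin^2\pi th(k)+O(t^2/R)$. The function $\varrho_k|k|^{-3}\sin^2\pi th(k)$ has integral $\frac12\pi^2t\int h\varrho\,d\theta=\pi^2ta$ over a sector of angle $2\pi/\nu$. Its gradient is $O(\min(t^2|k|^{-2},t|k|^{-3}))$, so sum and integral differ by $O(t^2\log(2/t))$.

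Now use interval increments. By Lemmas 1 and 2 and (5),
$$\mathbb E\Big|\mathcal K-L-\sum_nF_n\Big|^2\lesssim lW/N.$$
By Lemma 3(b), (5) and (21), $\sum_n\mathbb E_RF_n^2=a^0l(1+O(V^{-20}))$, where $a^0=a+O(\epsilon)$. By Lemma 2 and Cauchy–Schwarz, $\sum_n\mathbb E|F_n|^3\lesssim l^{3/2}V^{-19}$.

For nonresonant intervals, apply Lindeberg's replacement argument under $\mathbb E_R$ to the independent variables $\xi F_n+\xi'F_n'$. Their cross covariance is controlled by Lemma 3(a). For $|\xi|,|\xi'|\le V/\sqrt l$, the joint characteristic function equals $\exp(-a^0l(\xi^2+\xi'^2)/2)$ up to an error of expectation $O(V^{-16})$. Taking $\xi'=-\xi$ and $\xi'=0$, and averaging over $x,x'$, we get
$$\mathbb E\big|e^{-i\xi L}\hat P(\xi)-e^{-\xi^2L/2}\big|^2\lesssim V^{-16}.$$

Take a net with relative mesh $V^{-1}$ in $X$, relative mesh $V^{-5}$ in $l$, and mesh $V^{-2}$ in $\xi\sqrt l$. It has $O(V^{10})$ points, so with high probability the difference is at most $1/V$ on it. By (11) it is then $O(1/V)$ everywhere. Finally, the centred Poisson characteristic function is $e^{-\xi^2L/2}+O(L|\xi|^3)$.

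*Proof of (ii).* Here $|\xi|\lesssim V^{21}/\sqrt R$. Put $Q_0=V^{50}$. By Lemmas 1 and 2, with high probability the mean of $|D(r)-\sum_{|k|\le Q_0}T_k(r)|$ over $[R,4R]$ is at most $W\sqrt{R/Q_0}$. So we may truncate to $|k|\le Q_0$ with error $O(1/V)$ in $\hat P$, for all $X,l,\xi$ at once. The same error covers the rounding in $E^{\rm orb}_X$ and the truncation of (2) to harmonics with $j|k|\le Q_0$.

After truncation,
$$e^{i\xi(\mathcal K-L)}\quad\text{becomes}\quad\Phi_x=\prod_k\varphi_{x,k}\big(r_1h(k),r_2h(k)\big).$$
The product runs over primitive $|k|\le Q_0$. Each $\varphi_{x,k}$ is a unimodular function on $\mathbb R^2/\mathbb Z^2$ whose derivatives of any fixed order are $R^{o(1)}$. Call a Fourier mode $(j_1,j_2)$ *balanced* if $j_1+j_2=0$. The characteristic function $\Phi_x^*$ of the truncated $S$ is the same product with only the balanced modes kept in each factor.

By (5) and $N=Q_0^4$, these primitive vectors lie in distinct arcs $J_n$. The factors are therefore independent under $\mathbb E_R$. Modes larger than $R^{\kappa/5}$ are negligible. For two energies, a pair of modes produces $\mathrm e(\lambda h(k))$, where
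$$\lambda=(j_1+j_2)r_1+j_2t-(j_1'+j_2')r_1'-j_2't'.$$
Its expectation is negligible unless $|\lambda|\le R^{\kappa/5}$.

If $j_1+j_2\neq0$, then $|\partial\lambda/\partial r_1|\ge\frac12$, because $|dt/dr_1|=t/r_2\lesssim R^{-2\kappa}$. The same holds with primes. So outside a set of pairs $(x,x')$ of relative measure $O(R^{\kappa-1})$, only pairs of balanced modes contribute. For these $(x,x')$, the four terms in the expansion of $\mathbb E_R(\Phi_x-\Phi_x^*)\overline{(\Phi_{x'}-\Phi_{x'}^*)}$ agree factor by factor, up to negligible errors. Hence
$$\mathbb E\,|\langle\Phi_x-\Phi_x^*\rangle|^2\lesssim R^{\kappa-1}.$$

This average is Lipschitz in $(X/R^2,\,l/R,\,\xi\sqrt R)$ with constant $R^{o(1)}$. A net of $R^{1-2\kappa+o(1)}$ points therefore suffices, and the total failure probability is $R^{-\kappa+o(1)}$. ∎

### 2.6 Proof of the Theorem

It remains to treat $l\ge V^{40}$. Let $P'$ be as in Proposition 7, with $C$ an upper bound for $a$ and $1/a$. Both $P$ and $P'$ give mass $O(1/W)$ to $|K-L|>W^3\sigma$, by (11) and Chebyshev's inequality respectively.

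The law $P'$ also satisfies (14). For the Poisson law, unimodality bounds the left side by $O(|j|/\sqrt L)$. For $E_X^{\rm orb}$, use Lemma 6 with $z=1/W$. For nonexceptional $x$, the variable $S/\sigma$ has bounded variance and a density with derivative $O(W^4)$. A shift of $S$ by $j$ thus costs $O(1/W+W^5|j|/\sigma)$.

Let $U$ be uniform on the integers in $[0,\ell]$, where $\ell=\sigma W^{-18}$. Then
$$\|P-P'\|_1\lesssim W^{-1}+\|(P-P')*U\|_1\lesssim W^{-1}+(W^3\sigma)^{1/2}\|(P-P')*U\|_2.$$
Put $\xi_1=W^{41}/\sigma$. Proposition 7 and the bound $|\hat U(\xi)|\lesssim1/(\ell|\xi|)$ give
$$W^3\sigma\,\|(P-P')*U\|_2^2\lesssim W^3\sigma\Big(\frac{\xi_1}{V^2}+\frac1{\ell^2\xi_1}\Big)\lesssim W^{-2}.$$
Thus $\|P-P'\|_1\lesssim1/W\le\eta(X)/\log R$, which proves (3) and (4). ∎

## 3. Properties of limiting $E(K,L)$ function

We prove the Corollary, using the Theorem with $\eta=1/\log X$. The implication (b)⇒(c) is immediate.

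**(a)⇒(b).** By (3) we may assume $L\ge L_*$. Then $L\to\infty$ and $t\to0$. The variance of $S$ is the left side of (21), so it is $L(1+o(1))$.

Each fixed $S_k$ has variance $O(Rt^2\log(1/t))=o(L)$. Since $\Psi$ is Hölder continuous of order $\frac12$, we also have $|S_k|\lesssim\sqrt L/|k|$. Lindeberg's condition follows, so $S/\sqrt L$ tends to a standard Gaussian, uniformly in $x$.

Fix $z$ in Lemma 6. For nonexceptional $x$, dominated convergence of the characteristic functions shows that the densities converge uniformly, and hence in $L^1$. Now let $z\to0$. It follows that $E_X^{\rm orb}$ approaches in total variation the rounded Gaussian law of mean and variance $L$. By Stirling's formula, so does $E_{\rm Poisson}$. Equation (4) gives (b).

**(c)⇒(a).** Suppose that (c) holds and that $L\ge c\sqrt X$ along a subsequence. Take $x$ uniform in $[X,2X]$. Since $|S_k|\lesssim\sqrt R|k|^{-3/2}$, Hoeffding's lemma gives
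$$\log\mathbb E\,e^{uS/\sqrt R}\lesssim\sum_k\min\big(|u||k|^{-3/2},\,u^2|k|^{-3}\big)\lesssim|u|^{4/3}\qquad(|u|\ge1).\tag{22}$$
By (12) and (20) with $k=(1,0)$, the variance of $S/\sqrt R$ is bounded below.

Along a further subsequence, $S/\sqrt R$ therefore converges to a law of variance $v>0$ whose log-moment generating function $\psi$ obeys (22). By (4) and (c), this law is a weak limit of infinitely divisible laws, so it is infinitely divisible. The Lévy–Khintchine formula and $2(\cosh y-1)\ge y^2$ then give $\psi(u)+\psi(-u)\ge vu^2$. This contradicts (22). ∎

In particular, once $L\ge c\sqrt X$, no compound Poisson law of the form (1) approximates the true distribution, even if its parameters depend on $X$.

## 4. Systems with time-reversal symmetry

Reference [4] distinguishes Cases 1, 2 and 3 according as $\beta(+\infty)$ equals $0$, lies in $(0,1)$, or equals $1$. For $\nu=1$, the Theorem gives $\alpha_K=1$ and $\beta=0$ for almost every system. This is Case 1.

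For $\nu=2$, restore the degeneracy $H(m)=H(-m)$. The count and the mean density both double, so
$$E_X^{\rm full}(2K,L)=E_X(K,L/2),\qquad E_X^{\rm full}(2K+1,L)=0.$$
For almost every $h\in\mathcal H_2$, formula (1) thus holds in total variation throughout $L=o(\sqrt X)$, with
$$\beta(L)=\frac12,\qquad\alpha_{2K}(L)=\frac{(2K)!}{K!\,(2L)^K},\qquad\alpha_{2K+1}(L)=0.$$
This is Case 2. In both classes, Case 3 is confined to a shy set.

The quadratic Hamiltonians $m_1^2+\gamma m_2^2$ belong to $\mathcal H_2$. Shy sets have empty interior, so each of them has arbitrarily small smooth deformations to which these formulas apply.

## 5. Summary and Conclusion

For almost every Hamiltonian in $\mathcal H_\nu$, we have determined $E(K,L)$ in total variation, simultaneously for all $L\le X^{1-\kappa}$. The independent components postulated in the Berry–Robnik approach were constructed as sectors of the action plane. The coefficients in (1) were identified, and its range of validity is exactly $L=o(\sqrt X)$. For longer intervals the periodic-orbit series (2) gives the distribution down to individual values of $K$.

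The results concern two degrees of freedom and generic Hamiltonians. They do not decide the Berry–Tabor conjecture for a prescribed system, or for a finite-dimensional family such as the rectangular billiards. The error can be any prescribed $X^{-o(1)}$, but we have not obtained a power saving.

## Appendix A: Proof of Lemma 1

For one of the vectors $w=w_b$, integration by parts and Schur's test give
$$\mathbb E_0\Big|\sum_kA_k(w)\,\mathrm e(r\delta k\cdot w)\Big|^2\lesssim\sum_{k,k'}\frac{\|A_k\|_{C^3}\|A_{k'}\|_{C^3}}{(1+R|k-k'|)^3}\lesssim\sum_k\|A_k\|_{C^3}^2.\tag{A1}$$

Take a fixed finite smooth partition of unity near $\Omega$. One member is supported in the interior of $\Omega$, and its lattice sum equals its integral up to a negligible error. Every other member $\chi$ is supported in a small disc, in which $\partial\Omega$ has its normals inside some $\{\phi_b=1\}$. There $\chi\mathbf 1_\Omega=\chi\mathbf 1_{\Omega'+\delta w}$, with $\Omega'$ independent of $w=w_b$.

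For $k\neq0$, the divergence theorem and stationary phase give
$$r^2\widehat{\chi\mathbf 1_\Omega}(rk)=\frac{\sqrt r}{2\pi|k|^{3/2}}\sum_\pm\chi(\Gamma_{\pm k})\sqrt{\varrho_{\pm k}}\;\mathrm e\big(\mp(rh(\pm k)-\tfrac38)\big)+q_k(w)\,\mathrm e(-r\delta k\cdot w).$$
Here $\Gamma_k$ is the boundary point with normal $k$, and $\|q_k\|_{C^3}\lesssim R^{-1/2}|k|^{-5/2}$.

By (A1), the Poisson summation series for $\sum_m(\chi\mathbf 1_\Omega)(m/r)$ converges in mean square. Mollification identifies its sum, because almost surely no lattice point lies on $r\partial\Omega$. Again by (A1), the remainders and the main terms with $|k|>R^2$ have mean square $O(1/R)$. Sum over $\chi$ and divide by $\nu$. ∎

## Appendix B: Proof of Lemma 2

Restrict to directions in one set $\{\phi_b=1\}$. Finitely many such sets cover the circle, and each $I_n$ lies in one of them. There $h(k)$ depends on $(u,w)=(u_b,w_b)$ through $\delta(u|k|+w\cdot k)$, and $\varrho_k$ through $\delta u$.

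We can write $d_k={\rm Re}[A_k\,\mathrm e(r\delta(u|k|+w\cdot k))]$, where $A_k$ and its $(u,w)$-derivatives of any fixed order are $O(b_k)$. For an interval increment we take $r=r_1$ if $t|k|\lesssim1$, and otherwise treat its two ends separately. The second moment bounds now follow from (A1).

For (9) we use the following theorem [16]. Suppose $\hat f$ is supported in the $\lambda^{-1}$-neighbourhood of the cone $\{\zeta_1^2+\zeta_2^2=\zeta_3^2,\ \frac12\le\zeta_3\le1\}$. Let $f=\sum_\theta f_\theta$ be its decomposition by a smooth partition of unity into sectors of angle $\lambda^{-1/2}$. Then for every $\varepsilon>0$,
$$\|f\|_{L^4(\mathbb R^3)}\le C_\varepsilon\lambda^\varepsilon\Big\|\Big(\sum_\theta|f_\theta|^2\Big)^{1/2}\Big\|_{L^4(\mathbb R^3)}.\tag{B1}$$
Let $\Lambda(R)$ be $1$ plus the supremum, over $\lambda\le R^3$, of the fourth power of the best constant. Then $\Lambda(R)=R^{o(1)}$.

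Fix a dyadic $Q\le R^2$. Let $\mathcal A_n$ be the set of $k\in J_n$ with $Q\le|k|<2Q$. Let $M_n$ count the quadruples in $\mathcal A_n$ with
$$k_1+k_2=k_3+k_4,\qquad\big||k_1|+|k_2|-|k_3|-|k_4|\big|\le1/R.$$
Expand the fourth power and integrate by parts twenty times in $(u,w)$. With $b=R^{1/2}Q^{-3/2}\min(1,sQ)$, this gives
$$\sum_n\mathbb E_0\Big|\sum_{k\in\mathcal A_n}d_k\Big|^4\lesssim b^4\Big(\sum_nM_n+Q^8R^{-20}\Big).\tag{B2}$$
Here we used that, by Cauchy–Schwarz, any other interval of length $1/R$ for the defect in lengths contains $O(M_n)$ quadruples.

Apply (B1) with $\lambda=QR$ and
$$\hat f(\zeta)=\sum_{k\in\mathcal A_n}g\Big(\lambda\Big(\zeta-\frac{(k,|k|)}{2Q}\Big)\Big).$$
Here $g\ge0$ is a smooth bump supported in the unit ball and equal to $1$ on the ball of radius $\frac12$. On expanding both fourth powers by Plancherel's theorem, all terms are nonnegative. Hence $M_n\lesssim\Lambda M_n'$, where $M_n'$ counts the solutions of $k_1+k_2=k_3+k_4$ in which the angles between $k_1,k_3$ and between $k_2,k_4$ are $O((QR)^{-1/2})$.

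Put $z=k_1-k_3=k_4-k_2$. The terms with $z=0$ contribute
$$\sum_n|\mathcal A_n|^2\lesssim Q^4/N+Q^3.$$
If $z\ne0$, then $|k_1\wedge z|$ and $|k_2\wedge z|$ are $O(Y)$, where $Y=Q^{3/2}R^{-1/2}$. Counting along lattice lines parallel to $z$ leaves $O(Q(\gcd(z)+Y)/|z|)$ choices for each of $k_1$ and $k_2$. The sum of the squares of these numbers over $0<|z|\le4Q$ is $O(Q^3+Q^2Y^2\log 2Q)$. Therefore
$$\sum_nM_n\lesssim W\big(Q^4/N+Q^3+Q^5/R\big).$$

The right side of (B2) is thus at most a constant times
$$WR^2\min(1,sQ)^4\Big(\frac1{NQ^2}+\frac1{Q^3}+\frac1{RQ}\Big).$$
This decreases geometrically on both sides of $Q=1/s$. Minkowski's inequality over the dyadic $Q$ gives (9). ∎
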